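# Semidensities and Deformations of Singular Calabi–Yau Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study deformations of projective Calabi–Yau varieties by means of the Cartan calculus on the derived de Rham complex. We extend the Bogomolov–Tian–Todorov theorem to Du Bois singularities, in every dimension and with a singular locus of any dimension: all obstructions come from the singularities. We apply this to smoothing. We also show that locally trivial deformations of a terminal Calabi–Yau threefold can be obstructed, which answers a question of Bakker, Guenancia and Lehn.

*Contents*

1. Introduction
2. Semidensities on a singular variety
3. The master equation and obstruction classes
4. Obstructions and the singular locus
5. Locally trivial deformations
6. Discussion

Appendix. Vector fields and the Du Bois complex

## 1. Introduction

A *Calabi–Yau variety* will mean a connected reduced projective Gorenstein scheme $X$ over $\mathbb C$, of dimension $n\ge2$, with $\omega_X\cong\mathcal O_X$. We denote its cotangent complex by $L$ and put
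$$T^i=\mathrm{Ext}^i(L,\mathcal O_X),\qquad \mathcal T^i=\mathcal Ext^i(L,\mathcal O_X).$$
Throughout, $A'\to A$ is a surjection of local Artin $\mathbb C$-algebras with one-dimensional kernel $I$. A flat deformation $X_A$ has an *obstruction class* $o\in T^2\otimes I\cong T^2$, which vanishes exactly when $X_A$ extends over $A'$. The space $T^2$ is assembled from subquotients of
$$H^2(X,\mathcal T^0),\qquad H^1(X,\mathcal T^1),\qquad H^0(X,\mathcal T^2).\tag{1.1}$$
The last two groups live on the singular locus. For smooth $X$ only the first is present, and the Bogomolov–Tian–Todorov theorem [32, 33] says that $o$ is nevertheless always zero.

This paper is about the form which that theorem takes for singular $X$.

The theorem survives for nodes, by work of Kawamata, Ran and Tian (see [19, 30]), and for terminal threefolds, by Namikawa [26]. Gross found obstructed examples with canonical singularities [14]. In [13] he put forward, for threefolds, the principle that the obstructions to deforming $X$ are those to deforming its singularities. The strongest results known to us are the following.

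**Statement 1.** *Obstructions are local along the singular locus for threefolds with canonical singularities* [13], *and in any dimension for isolated Du Bois singularities* (Imagi [18]; Friedman [9], assuming $H^1(\mathcal O_X)=0$). *There are no obstructions for local complete intersections with 1-Du Bois singularities* (Friedman and Laza [10]).

**Statement 2.** *Locally trivial deformations are unobstructed for quotient singularities and for certain isolated singularities* (see [12]).

Two problems remain. One is Gross's principle for non-isolated singularities when $n\ge4$. The other, posed in [2], is whether locally trivial deformations are unobstructed for all log terminal varieties with numerically trivial canonical class.

We solve the first problem under the assumption
$$X\text{ is Du Bois,}\quad\text{or}\quad H^1(X,\mathcal O_X)=0.\tag{1.2}$$
Canonical, log canonical and semi-log canonical singularities are Du Bois [21, Ch. 6], and the second alternative allows any singularities. Theorem 1 says that $X_A$ extends if and only if its formal completion along the singular locus does. In the Du Bois case it also says that the first group in (1.1) never obstructs. In particular,
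$$H^1(X,\mathcal T^1)=H^0(X,\mathcal T^2)=0\ \Longrightarrow\ \mathrm{Def}(X)\text{ is smooth}.$$

There are two applications. The first is a smoothing criterion for non-isolated singularities. The second concerns the question of [2]. On a Du Bois Calabi–Yau variety a locally trivial deformation always extends over $A'$ as a flat deformation. However, it need not extend as a locally trivial one (Theorem 2).

Our tool is the Cartan calculus on the derived de Rham complex. We describe its transpose in the language of Khudaverdian [20]: the odd Laplacian acts on semidensities with no choice of volume form, it is the exterior differential in another guise, and a Hamiltonian acts through its commutator with this operator. On the side of forms, this calculus carries over to the graded manifolds which resolve a singular variety.

For smooth varieties the resulting identity is the Tian–Todorov lemma, in the form used in [3, 16]. Its consequence, Proposition 1, is a singular version of the Kodaira principle of Clemens and Manetti [5, 23]. Derived de Rham cohomology was used to annihilate obstructions for sheaves in [29]. The new point is that the Hodge spectral sequence of the cotangent complex need not degenerate. The classes which survive in it are already enough to confine $o$ to the singularities.

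Section 2 sets up semidensities, and Section 3 derives the constraint on $o$ from the master equation. Section 4 proves Theorem 1 and the smoothing criterion. Section 5 treats locally trivial deformations. A lemma on vector fields is proved in the Appendix.

## 2. Semidensities on a singular variety

Here we recall the odd Laplacian and adapt it to a resolvent of $X$.

Let $M$ be a manifold. Functions on the odd symplectic supermanifold $\Pi T^*M$ are multivector fields on $M$, and semidensities are multivector fields with values in volume forms. By [20], the operator $\Delta=\sum\partial^2/\partial x^i\partial\theta_i$ on semidensities is independent of Darboux coordinates, and a Hamiltonian $Q$ acts by the graded commutator $[Q,\Delta]$.

A semidensity pairs with a differential form by contraction and integration. Up to sign, this pairing makes $\Delta$ the transpose of $d$. It makes multiplication by the Hamiltonian $Q_\xi$ of a vector field $\xi$ the transpose of the contraction $i_\xi$. This description still makes sense with infinitely many graded coordinates, so we adopt it.

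Choose a finite affine cover of $X$, and let $U_\alpha$ run over the intersections of its members. A *resolvent* is a cofibrant diagram of differential graded algebras $(R_\alpha,\delta)$ resolving the diagram $\mathcal O(U_\alpha)$. Each $R_\alpha$ is a free graded commutative algebra in degrees $\le0$. Let $\mathfrak g$ be the differential graded Lie algebra of derivations of the diagram $R$. We use the following facts [28, 24, 17].

* The diagram $\Omega^1_R$ represents $L$, and $H^i(\mathfrak g)=T^i$.
* Every flat deformation $X_A$ is resolved by $(R\otimes A,\delta+\xi)$, where $\xi\in\mathfrak g^1\otimes\mathfrak m_A$ and $(\delta+\xi)^2=0$.
* Lift $\xi$ to $\mathfrak g^1\otimes\mathfrak m_{A'}$, keeping the same letter. Then, up to sign, $o$ is the class of
$$c=[\delta,\xi]+\tfrac12[\xi,\xi]\in\mathfrak g^2\otimes I.\tag{2.1}$$

Let $C$ be the total Čech complex of the diagram $\prod_p\Omega^p_R$. It is filtered by the subcomplexes $F^pC$ of forms of degree at least $p$. For $\xi\in\mathfrak g$, let $i_\xi$ be the derivation with $i_\xi f=0$ and $i_\xi df=\xi(f)$. With graded commutators,
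$$\mathcal L_\xi=[i_\xi,d],\qquad[\mathcal L_\xi,i_\eta]=i_{[\xi,\eta]},\qquad[i_\xi,i_\eta]=0.\tag{2.2}$$
These operators commute, in the graded sense, with the Čech differential $\partial$. The differential of $C$ is
$$D=\partial+\mathcal L_\delta+d.$$

The quotient $C_0=C/F^1C$ has differential $D_0=\partial+\delta$ and computes $H^*(X,\mathcal O_X)$. Write $\rho:C\to C_0$ for the projection. If $\beta\in F^1C$ is a cocycle of total degree $m$, its one-form component $\beta_1$ defines a class in $H^{m-1}(X,L)$.

**Definition.** *A semidensity on $X$ is a linear functional on $C$ which vanishes on some $F^pC$. The operator $\Delta$ and multiplication by $Q_\xi$ are the transposes of $d$ and $i_\xi$.*

A trivialization of $\omega_X$ gives a closed semidensity $\mathbf s$, namely a functional on $C_0$ inducing the trace $H^n(X,\mathcal O_X)\cong\mathbb C$. By Serre duality, composition gives a perfect pairing
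$$\mathrm{Ext}^2(K,\mathcal O_X)\times H^{n-2}(X,K)\to H^n(X,\mathcal O_X)\tag{2.3}$$
for every bounded above complex $K$ with coherent cohomology. For $K=L$, the value of this pairing on $o$ and $[\beta_1]$ is $\pm[i_c\beta_1]$. Thus $o$ is determined by the semidensity $Q_c\mathbf s$.

## 3. The master equation and obstruction classes

We show that $Q_c\mathbf s$ vanishes on the cocycles of $F^1C$. The computation is made on the side of forms.

Let $\xi$ and $c$ be as in (2.1). The operator $i_\xi$ on $C\otimes A'$ is nilpotent and has degree zero. By (2.2),
$$[i_\xi,D]=\mathcal L_\xi-i_{[\delta,\xi]},\qquad[i_\xi,[i_\xi,D]]=-i_{[\xi,\xi]},$$
and all further commutators vanish. Hence
$$e^{i_\xi}De^{-i_\xi}=D+\mathcal L_\xi-i_c.\tag{3.1}$$
The transpose of (3.1) is the Batalin–Vilkovisky identity for the semidensity $e^{Q_\xi}\mathbf s$. The last term measures the failure of the master equation.

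Put $\Phi=\rho\,e^{i_\xi}$ and $D_\xi=D_0+\xi$. Since $\mathfrak m_{A'}I=0$, formulas (3.1) and (2.1) give
$$D_\xi\Phi=\Phi D+\rho\,i_c,\qquad D_\xi^2=c.\tag{3.2}$$

**Proposition 1.** *Suppose that $\rho:H^m(C)\to H^m(X,\mathcal O_X)$ is surjective. Then $o\circ[\beta_1]=0$ in $H^{m+1}(X,\mathcal O_X)$ for every cocycle $\beta\in F^1C$ of degree $m$.*

*Proof.* First work modulo $I$. By (3.2), $\Phi$ is then a map of complexes $(C\otimes A,D)\to(C_0\otimes A,D_\xi)$, equal to $\rho$ modulo $\mathfrak m_A$. Let $Z^m$ be the space of cocycles of degree $m$ in $C$.

We claim that for any ideal $J\subset A$, every $D_\xi$-cocycle $z\in C_0^m\otimes J$ has the form
$$z=\Phi(\gamma)+D_\xi y,\qquad\gamma\in Z^m\otimes J,\quad y\in C_0^{m-1}\otimes J.\tag{3.3}$$
Indeed, $z$ is a $D_0$-cocycle modulo $\mathfrak m_AJ$, so the hypothesis gives (3.3) modulo $\mathfrak m_AJ$. The error is a $D_\xi$-cocycle with coefficients in $\mathfrak m_AJ$. We repeat the step, and the process stops because $\mathfrak m_A$ is nilpotent.

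Since $\rho(\beta)=0$, the claim applies to $z=\Phi(\beta)$ with $J=\mathfrak m_A$. Lift $\gamma$ to $Z^m\otimes\mathfrak m_{A'}$ and $y$ to $C_0^{m-1}\otimes\mathfrak m_{A'}$. Over $A'$ we then have
$$u=\Phi(\beta-\gamma)-D_\xi y\in C_0^m\otimes I.$$
Apply $D_\xi$ and use (3.2). The terms $i_c\gamma$ and $c(y)$ vanish because $\mathfrak m_{A'}I=0$, and $D_\xi u=D_0u$ for the same reason. What remains is
$$D_0u=\rho\,i_c\beta=i_c\beta_1.$$
So $i_c\beta_1$ is a coboundary. ∎

## 4. Obstructions and the singular locus

In this section $X$ is a Calabi–Yau variety satisfying (1.2). We find out how many classes $[\beta_1]$ there are, and draw the consequences.

### 4.1 Comparison with the Du Bois complex

Let $(\underline\Omega^\bullet,F)$ be the Du Bois complex of $X$, with graded pieces $\underline\Omega^p[-p]$. The variety is called Du Bois if $\mathcal O_X\to\underline\Omega^0$ is an isomorphism. We need two known results.

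* The complex $\underline\Omega^\bullet$ computes $H^*(X,\mathbb C)$, and its Hodge spectral sequence degenerates at $E_1$ [6]. So the map $H^m(F^p)\to H^m(X,\mathbb C)$ is injective, and the map $H^m(F^p)\to H^{m-p}(X,\underline\Omega^p)$ is surjective.
* The completed derived de Rham complex $C$ also computes $H^*(X,\mathbb C)$. More precisely, the natural filtered map $C\to R\Gamma(X,\Omega^\bullet_X)\to R\Gamma(X,\underline\Omega^\bullet)$ is an isomorphism on total cohomology ([7]; [4, §§4–5]).

Denote by $\kappa:L\to\Omega^1_X\to\underline\Omega^1$ the corresponding map in form degree one.

**Lemma 1.** a) *The map $\rho:H^{n-1}(C)\to H^{n-1}(X,\mathcal O_X)$ is surjective.*

b) *Every element of $H^{n-2}(X,\underline\Omega^1)$ equals $\kappa[\beta_1]$ for some cocycle $\beta\in F^1C$ of degree $n-1$.*

*Proof.* The map $\iota:H^{n-1}(\mathcal O_X)\to H^{n-1}(\underline\Omega^0)$ is injective. This is clear if $X$ is Du Bois. If $H^1(\mathcal O_X)=0$, its source vanishes by duality. The composite $\iota\rho$ is surjective by the two results above, and a) follows.

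For b), lift the given element to $\gamma\in H^{n-1}(F^1\underline\Omega^\bullet)$. Let $\gamma'\in H^{n-1}(C)$ have the same image as $\gamma$ in $H^{n-1}(X,\mathbb C)$. Then $\iota\rho(\gamma')=0$, so $\rho(\gamma')=0$. Therefore $\gamma'$ is represented by a cocycle $\beta\in F^1C$. The image of $\beta$ in $H^{n-1}(F^1\underline\Omega^\bullet)$ is $\gamma$, because this group injects into $H^{n-1}(X,\mathbb C)$. ∎

**Proposition 2.** *The map $\kappa^*:\mathrm{Ext}^2(\underline\Omega^1,\mathcal O_X)\to T^2$ is injective, and its image contains no nonzero obstruction class.*

*Proof.* By (2.3), $\kappa^*$ is dual to $H^{n-2}(X,L)\to H^{n-2}(X,\underline\Omega^1)$, which is surjective by Lemma 1b.

Suppose that $o=o'\circ\kappa$, and take $b\in H^{n-2}(X,L)$. Choose $\beta$ with $\kappa[\beta_1]=\kappa b$. By Lemma 1a and Proposition 1,
$$o\circ b=o'\circ\kappa b=o'\circ\kappa[\beta_1]=o\circ[\beta_1]=0.$$
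Since $b$ is arbitrary, $o=0$ by (2.3). ∎

### 4.2 Locality of obstructions

Complete $\kappa$ to a triangle $K\to L\to\underline\Omega^1$. Let $\Sigma$ be the smallest closed set outside which $K$ is acyclic. It is contained in the singular locus. There are two situations in which $o$ lies in the image of $\kappa^*$.

For the first, let $Z\supset\Sigma$ be closed, and let $\widehat{\mathcal O}$ be the completion of $\mathcal O_X$ along $Z$. Suppose that the completion of $X_A$ along $Z$ has a flat extension over $A'$. Obstruction classes are functorial for morphisms of ringed spaces [17, III.2], so $o$ maps to zero in $\mathrm{Ext}^2(L,\widehat{\mathcal O})$.

The sheaf $\widehat{\mathcal O}$ is flat over $\mathcal O_X$, and $K$ is bounded above with coherent cohomology. Therefore
$$R\mathcal Hom(K,\widehat{\mathcal O})=R\mathcal Hom(K,\mathcal O_X)\otimes\widehat{\mathcal O}=R\mathcal Hom(K,\mathcal O_X).$$
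The second equality holds because the cohomology sheaves are coherent and supported on $Z$. It follows that $o$ restricts to zero in $\mathrm{Ext}^2(K,\mathcal O_X)$, so $o$ lies in the image of $\kappa^*$.

For the second situation, put $\mathcal N=R\mathcal Hom(\underline\Omega^1,\mathcal O_X)$.

**Lemma 2.** *If $X$ is Du Bois, then $\mathcal H^i\mathcal N=0$ for $i<0$, and $\kappa$ induces an isomorphism $\mathcal H^0\mathcal N\cong\mathcal T^0$.*

The proof is in the Appendix. By this lemma, the canonical map $\mathcal T^0\to R\mathcal Hom(L,\mathcal O_X)$ factors through $\mathcal N$. So the image of $H^2(X,\mathcal T^0)$ in $T^2$ lies in the image of $\kappa^*$.

Applying Proposition 2 in both situations gives the main result.

**Theorem 1.** *Let $X$ be a Calabi–Yau variety satisfying (1.2), and let $X_A$ be a flat deformation.*

a) *Let $Z$ be the singular locus of $X$, or any closed set containing $\Sigma$. Then $X_A$ extends over $A'$ if and only if its formal completion along $Z$ does.*

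b) *Suppose that $X$ is Du Bois. If $o$ lies in the image of $H^2(X,\mathcal T^0)$, then $o=0$. Consequently $\mathrm{Def}(X)$ is cut out, in a smooth germ of dimension $\dim T^1$, by at most*
$$h^1(X,\mathcal T^1)+h^0(X,\mathcal T^2)$$
*equations.*

For the last assertion, note that $T^2/\operatorname{im}H^2(X,\mathcal T^0)$ is a complete obstruction space by the first one. The local-to-global spectral sequence bounds its dimension.

### 4.3 Application to local complete intersections

Let $X$ be a local complete intersection. Then $L=\Omega^1_X$, and deformations of affine open subsets are unobstructed. If $X$ is also Du Bois, then $\Sigma$ is by definition the set of points which are not 1-Du Bois. A finite set lies in an affine open subset, so Theorem 1a gives the following.

**Corollary 1.** *If $X$ is a local complete intersection satisfying (1.2) and $\Sigma$ is finite, then $\mathrm{Def}(X)$ is smooth. In particular, this holds for arbitrary isolated complete intersection singularities when $H^1(X,\mathcal O_X)=0$.*

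For projective varieties this contains the unobstructedness theorems of [9, 10, 18, 26]. Its last assertion needs no Du Bois condition.

Now let $\Sigma$ have any dimension, and let $X$ be Du Bois. Mustață and Popa proved that for a Du Bois local complete intersection the map $\mathcal N\to R\mathcal Hom(\Omega^1_X,\mathcal O_X)$ is injective on cohomology sheaves [25, Theorem A with $k=1$]. Put
$$\mathcal Q=\mathcal T^1/\mathcal H^1\mathcal N.$$
Together with Lemma 2, their theorem shows that the cone of this map is $\mathcal Q[-1]$. By biduality the support of $\mathcal Q$ is $\Sigma$. We obtain an exact sequence
$$T^1\to H^0(\mathcal Q)\to\mathrm{Ext}^2(\underline\Omega^1,\mathcal O_X)\xrightarrow{\ \kappa^*\ }T^2\to H^1(\mathcal Q).\tag{4.1}$$

**Corollary 2.** *Let $X$ be a Du Bois Calabi–Yau variety which is a local complete intersection.*

1) *The map $T^1\to H^0(\mathcal Q)$ is surjective, and $H^1(\mathcal Q)$ is a complete obstruction space.*

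2) *Suppose that every singular point is a hypersurface singularity which is not 1-Du Bois. If $\mathcal Q$ is globally generated and $H^1(\mathcal Q)=0$, then $X$ is smoothable.*

*Proof.* Part 1) follows from (4.1) and Proposition 2.

In part 2), the base of the Kuranishi family is smooth by 1). At a singular point $x$ the module $\mathcal T^1_x$ is cyclic and $\mathcal Q_x\ne0$, so $\mathcal T^1\otimes\mathbb C_x\cong\mathcal Q\otimes\mathbb C_x$. By 1) and global generation, $T^1$ maps onto this line.

Hence, in a local equation $f+\sum t_jg_j+O(t^2)$ of the family, some $g_j(x)$ is nonzero. The total space is therefore smooth along $X$. By properness and Sard's theorem, a general nearby fibre is smooth. ∎

For isolated singularities the conditions on $\mathcal Q$ are automatic, and 2) recovers smoothing results of the kind proved in [27, 13, 11]. For normal crossings, compare [8].

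## 5. Locally trivial deformations

We turn to the question of [2]. A locally trivial deformation $X_A$ is glued from trivial ones by exponentials of vector fields. The obstruction to a locally trivial extension is a class in $H^2(X,\mathcal T^0)$, and its image in $T^2$ is $o$. If a flat extension exists, its local differences from the trivial extensions form a global section of $\mathcal T^1\otimes I$. So Theorem 1b has the following consequence.

**Corollary 3.** *Let $X$ be a Du Bois Calabi–Yau variety. Every locally trivial deformation over $A$ has a flat extension over $A'$. If $H^0(X,\mathcal T^1)=0$, then locally trivial deformations are unobstructed.*

Thus a locally trivial deformation can be obstructed only if every flat extension is forced to change the singularities. We construct a threefold where this happens.

Luengo [22] showed that the plane curve
$$\Gamma:\quad f=x^9+z(xz^3+y^4)^2=0$$
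has a single singular point, of type $A_{35}$, and that its space of locally trivial embedded deformations is not smooth. So for some $A'\to A$ there is a locally trivial deformation $\{f_A=0\}\subset\mathbb P^2_A$ which has no locally trivial extension in $\mathbb P^2_{A'}$.

Choose a smooth curve $\{h=0\}$ of degree nine meeting $\Gamma$ transversally. Let $X$ be the Weierstrass elliptic fibration over $\mathbb P^2$ given by
$$v^2=u^3+fh,\tag{5.1}$$
where $u$ and $v$ are fibre coordinates on $\mathcal O(6)$ and $\mathcal O(9)$. Since $fh$ is a section of $\omega_{\mathbb P^2}^{-6}$, we have $\omega_X\cong\mathcal O_X$.

The threefold is smooth along the section at infinity. It has 81 singular points of the form $v^2=u^3+ab$, and one of the form $v^2=u^3+a^2+b^{36}$. These are isolated compound Du Val points, hence terminal. The group $G=\mu_3\times\mu_2$ acts on $X$ by scaling $u$ and $v$.

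Define $X_A$ by replacing $f$ with $f_A$ in (5.1). The curve $\{f_Ah=0\}$ is a locally trivial deformation. So, locally on $\mathbb P^2$, a change of coordinates turns $f_Ah$ into $e\cdot fh$ with $e\equiv1$ modulo $\mathfrak m_A$. The unit $e$ has a sixth root and can be absorbed into $u$ and $v$. Thus $X_A$ is locally trivial, and it is glued on an invariant affine cover by exponentials of $G$-invariant vector fields.

Suppose that $X_A$ has a locally trivial extension over $A'$. Its obstruction cocycle may be chosen invariant, and it is a coboundary. By averaging, it is the coboundary of an invariant cochain. Hence there is an extension which is again glued by invariant vector fields.

Invariant vector fields are tangent to the surface $S=\{u=0\}$, which is a connected component of the fixed scheme of $\mu_3$. They descend to $S/\mu_2=\mathbb P^2$. There they are tangent to the branch curve $\{fh=0\}$, and so to $\Gamma$, since derivations in characteristic zero preserve minimal primes.

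These fields glue a locally trivial deformation of the pair $(\mathbb P^2,\Gamma)$ over $A'$, extending $(\mathbb P^2_A,\{f_A=0\})$. As $H^1(T_{\mathbb P^2})=0$, its ambient space can be identified with $\mathbb P^2_{A'}$ compatibly with $\mathbb P^2_A$. This contradicts the choice of $f_A$, and proves the following.

**Theorem 2.** *The variety (5.1) is a projective Calabi–Yau threefold with terminal singularities whose space of locally trivial deformations is not smooth.*

Its full deformation space is smooth, by [26] or Corollary 1.

## 6. Discussion

Proposition 1 does not use the Calabi–Yau condition. It constrains the obstructions of every projective Du Bois variety. Triviality of $\omega_X$ enters through the duality (2.3), which turns that constraint into a statement about $o$ itself.

Our proofs cover projective varieties, whereas [9, 18] also treat non-projective spaces with isolated singularities. It is natural to ask for a version of Theorem 1 for compact Kähler spaces, and for pairs with an anticanonical divisor. We have not proved these.

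Obstructions along the singular locus do occur, by [14]. For Du Bois local complete intersections, Corollary 2 places them in the single group $H^1(\mathcal Q)$. Geometric conditions which make this group vanish would give further smoothing theorems.

## Appendix. Vector fields and the Du Bois complex

We prove Lemma 2. Besides functoriality, étale base change and the Künneth formula, we use two properties of Du Bois complexes ([15, Exp. V]; see also [31, §3]).

* Steenbrink's vanishing theorem gives $\mathcal H^i\underline\Omega^1_Y=0$ for $i\ge\dim Y$.
* A general hyperplane section $H$ of a Du Bois variety $Y$ is Du Bois, and there is a triangle
$$\mathcal O_H(-H)\to\underline\Omega^1_Y\otimes^{\mathbf L}\mathcal O_H\to\underline\Omega^1_H.$$

*Injectivity.* For $i\ge1$ the triangle gives $\mathcal H^i\underline\Omega^1_Y|_H\cong\mathcal H^i\underline\Omega^1_H$. Cut $X$ by $n-i$ general hyperplanes and apply the vanishing theorem. This shows that the support of $\mathcal H^i\underline\Omega^1$ has codimension at least $i+1$.

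Since $X$ is Cohen–Macaulay, it follows that $\mathcal Ext^j(\mathcal H^i\underline\Omega^1,\mathcal O_X)=0$ for $i\ge1$ and $j\le i$. Hence $\mathcal N$ has no negative cohomology, and $\mathcal H^0\mathcal N$ embeds in the torsion-free sheaf $\mathcal Hom(\mathcal H^0\underline\Omega^1,\mathcal O_X)$. The map $\mathcal H^0\mathcal N\to\mathcal T^0$ is an isomorphism on the smooth locus, so it is injective.

*Surjectivity.* Let $\theta$ be a vector field on an affine neighbourhood $U=\{g_1=\dots=g_r=0\}\subset\mathbb A^N$ of a point $p$. Consider the equations
$$g_j\big(x+t\theta(x)+t^2y\big)=0$$
for $y$. The formal flow $e^{t\theta}$ solves them in the completed local ring of $U\times\mathbb A^1$ at $(p,0)$. By Artin approximation [1], they have a solution on an étale neighbourhood $W$ of this point. This gives a morphism $a:W\to U$ with $a^*b\equiv b+t\theta(b)$ modulo $t^2$ for every function $b$.

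By the Künneth formula, $\underline\Omega^1_W$ has the direct summand $\underline\Omega^0_W\,dt=\mathcal O_W\,dt$. We get a morphism
$$\mathbf La^*\underline\Omega^1_U\to\underline\Omega^1_W\to\mathcal O_W.$$
Restrict it to $W_0=\{t=0\}$, where $a$ is the étale projection to $U$. The result is a morphism $\underline\Omega^1_{W_0}\to\mathcal O_{W_0}$ which is contraction with $\theta$ on the smooth locus. Its image in $\mathcal T^0$ equals $\theta$, because $\mathcal T^0$ is torsion-free. So $\mathcal H^0\mathcal N\to\mathcal T^0$ is surjective étale locally, and hence surjective. ∎
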